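\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\K}{\mathcal K}
\newcommand{\LC}{L_{\mathbf C}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Flow equivalence and the classification of graph algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines when the $C^*$-algebras of two arbitrary countable
graphs are Morita equivalent, and when the equivalence can be chosen to
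preserve diagonals. Both answers are given in terms of the two-term complex
defined by $1-A^t$, filtered by the ideals of the graph monoid. We prove that
diagonal-preserving equivalence is generated by convergent sequences of
splittings, delays and additions of sources. We deduce the Abrams--Tomforde
conjectures for all countable graphs. For graphs with finitely many vertices
we disprove two cases of the generation conjecture of Eilers and Ruiz, and
show that one further move repairs the stable case.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to decide when two countable graphs have Morita
equivalent $C^*$-algebras, and how much of this relation is explained by the
constructions of symbolic dynamics. Bates and Pask \cite{bp} proved that
proper splittings and delays of an arbitrary graph preserve the Morita
equivalence class of its $C^*$-algebra. We identify the relation which these
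constructions generate when sources may be added and limits taken, and we give
a complete algebraic invariant for Morita equivalence itself.

The model is the theory of shifts of finite type. There splittings and delays
generate flow equivalence \cite{ps}. This relation was classified by Franks
\cite{f} in the irreducible case, and in general by Boyle and Huang
\cite{b,bh}, in terms of block equivalence of the matrices $1-A$. By
\cite{mm,ceor} it coincides with diagonal-preserving stable isomorphism of
Cuntz--Krieger algebras.

Building on \cite{r,so}, Eilers, Restorff, Ruiz and S{\o}rensen \cite{errs}
classified the $C^*$-algebras of all graphs with finitely many vertices, and
settled the conjectures of Abrams and Tomforde \cite{at} for these graphs.
With infinitely many vertices, the classifications known to us restrict the
ideal structure. Beyond the simple and AF cases, they cover for instance
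algebras with one ideal \cite{et}, purely infinite algebras with finitely many
ideals \cite{bm}, and extensions of AF algebras by the latter \cite{gr}.

Less is known about diagonals. Eilers and Ruiz \cite{er} conjectured that, for
graphs with finitely many vertices, diagonal-preserving isomorphism and its
stable version are generated by finite chains of splittings, reductions and
(in the stable case) source removals. The diagonal-preserving classification
was open even among graph algebras isomorphic to $\mathcal O_\infty$; see
\cite{er2}.

Our invariant is the complex defined by $1-A^t$, filtered by the ideals of the
graph monoid, up to homotopy. Section~\ref{complex} defines \emph{equivalence}
and \emph{oriented equivalence} of these complexes, and Section~\ref{inv}
proves invariance. Section~\ref{subs} deals with the moves coming from flow
equivalence and Section~\ref{flips} with two further constructions.
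Section~\ref{class} contains the classification, which is proved by a
back-and-forth argument fixing one vertex at a time. Section~\ref{moves}
relates our results to \cite{er}. For arbitrary countable graphs $E$ and $F$,
our main results are:

\begin{itemize}
\item[1.] $C^*(E)$ and $C^*(F)$ are Morita equivalent if and only if their
complexes are equivalent (Theorem~\ref{morita}).

\item[2.] They are stably isomorphic by a diagonal-preserving map if and only
if there is an oriented equivalence, if and only if $E$ and $F$ lead to a
common limit under splittings, delays and additions of sources
(Theorem~\ref{diag}).

\item[3.] If the rings $\LC(E)$ and $\LC(F)$ are Morita equivalent, or
isomorphic, then so are $C^*(E)$ and $C^*(F)$ (Corollary~\ref{atcor}).

\item[4.] For strongly connected graphs with infinitely many edges, $K$-theory
is a complete invariant for diagonal-preserving stable isomorphism
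(Corollary~\ref{kp}).

\item[5.] For graphs with finitely many vertices the two conjectures above are
false (Theorem~\ref{false}). The stable one becomes true on adding the Cuntz
splice in components with infinitely many edges (Theorem~\ref{finite}).
\end{itemize}

We do not decide whether the complex can be replaced by ordered filtered
$K$-theory, and we do not treat the gauge-equivariant conjectures of \cite{er}.

\section{The complex of a directed graph}\label{complex}

Graphs are countable and we use the conventions of \cite{bp}, so that
$s_e^*s_e=p_{r(e)}$. We write $\mathcal D_E$ for the closed span of the
$s_\mu s_\mu^*$, $G_E$ for the graph groupoid, $\LC(E)$ for the Leavitt path
algebra and $\mathcal R$ for the groupoid $\N\times\N$. We call $E$ and $F$
\emph{diagonally equivalent} if some isomorphism
$C^*(E)\otimes\K\to C^*(F)\otimes\K$ carries $\mathcal D_E\otimes c_0$ onto
$\mathcal D_F\otimes c_0$. By \cite[Theorem 4.2, Corollary 4.5]{crs} this holds
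if and only if $G_E\times\mathcal R\cong G_F\times\mathcal R$, if and only if
there is a diagonal-preserving isomorphism between full corners cut down by
multipliers of the diagonals.

A \emph{desingularisation} of $E$ is an out-delay which attaches an infinite
tail to each sink and infinite emitter and spreads its edges along the tail,
finitely many at each vertex. It is diagonally equivalent to $E$, and its
Leavitt path algebra has $\LC(E)$ as a full corner \cite[Lemma 4.3]{crs}. The
invariants of $E$ will be those of any desingularisation. So, unless we say
otherwise, \emph{graphs are row-finite and have no sinks} until
Section~\ref{moves}.

A \emph{vector} is a finite sum of vertices, and vectors are compared
coordinatewise. The \emph{row} of $v$ is $a_v=\sum_{s(e)=v}r(e)$. We
\emph{expand} a vector by repeatedly replacing a vertex by its row. The graph
monoid $M_E$ is the monoid of vectors modulo the relations $v=a_v$. We write
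$[x]$ for the class of $x$ and $\gen x$ for the order ideal it generates, and
we identify an ideal with the set of vertices in it. Grothendieck groups are
denoted by $\Gr$. The following facts from \cite[\S\S3--7]{amp} hold also if
sinks, which give no relation, are allowed.

\begin{itemize}
\item[(M1)] $M_E$ is the monoid of finitely generated projective modules over
$C^*(E)$, and over $\LC(E)$. It has Riesz refinement. Two vectors have the same
class if and only if they have a common expansion. The ideals are the saturated
hereditary sets, and the ideal generated by a hereditary set is the monoid of
that subgraph. Thus $w\in\gen x$ if and only if some expansion of $w$ is
supported on vertices reachable from $\supp x$.
\item[(M2)] (Separativity.) Two elements which generate the same ideal $I$ and
agree in $\Gr I$ are equal.
\end{itemize}

Let $C(E)$ be the complex $\partial:C_1(E)\to C_0(E)$ of free abelian groups
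with bases $\{\rho_v\}_{v\in E^0}$ and $E^0$, where $\partial\rho_v=v-a_v$. Its
homology is $K_*(C^*(E))$. A hereditary set $H$ spans a subcomplex $C(H)$, and
$H_0(C(I))=\Gr I$ for each ideal $I$. Comparing coefficients gives:

\begin{itemize}
\item[(M3)] If $\partial z=0$, then each vertex of $\supp z$ receives an edge
from $\supp z$. So $\partial$ is injective for an acyclic graph.
\end{itemize}

A \emph{component} is a maximal strongly connected subgraph containing a cycle.
It is \emph{cyclic} if it is a single cycle. A vertex on no cycle is
\emph{transient}. For a component $D$, let $I_D$ be the ideal it generates and
$J_D$ the ideal generated by the ranges of the edges leaving it. By (M1), $I_D$
is the disjoint union of $D$, $J_D$ and a set of transient vertices which reach
$D$. Hence $J_D$ is the largest proper ideal of $I_D$, the set $D\cup J_D$ is
hereditary, and the complex $C(D)$ of the graph $D$ is a quasi-isomorphic
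subcomplex of $C(I_D)/C(J_D)$. By (M3), if $z\in C_1(I_D)$ and $\partial z$ is
supported on $D\cup J_D$, then so is $z$.

If $D$ is cyclic there is exactly one homomorphism of $I_D$ onto $\N$. It is
$1$ on $D$ and has kernel $J_D$. Otherwise each $v\in D$ has two first-return
paths, so $[v]=[2v+c]$ for some $c$, and there is no such homomorphism. Adding
multiples of $v+c$, which generates $I_D$ and vanishes in $\Gr I_D$, we see:

\begin{itemize}
\item[(M4)] If $D$ is not cyclic and $y$ is a vector supported on $D\cup J_D$,
then every class in $\Gr I_D$ contains a vector $x\ge y$ supported on
$D\cup J_D$.
\end{itemize}

\begin{dfn}
An \emph{equivalence} from $E$ to $F$ consists of an isomorphism
$\theta:M_E\to M_F$ and a chain homotopy equivalence $\phi:C(E)\to C(F)$ such
that
\begin{itemize}
\item[(i)] $\phi$, a homotopy inverse and the two homotopies are
\emph{filtered}: they respect the subcomplexes $C(I)$ and $C(\theta I)$ for all
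ideals $I$;
\item[(ii)] for each $I$, the map $\Gr I\to\Gr\theta I$ induced by $\phi$ is
the one induced by $\theta$.
\end{itemize}
\end{dfn}

\begin{lem}
An equivalence determines a bijection $D\mapsto D'$ between the components of
$E$ and $F$, with $\theta I_D=I_{D'}$ and $\theta J_D=J_{D'}$. It preserves the
property of being cyclic.
\end{lem}

\begin{proof}
Suppose that $\theta I_D\setminus\theta J_D$ is acyclic. By (M3) the
corresponding quotient complex has $H_1=0$, so $D$ is not cyclic. The monoid of
this acyclic graph then has an element $x\ne0$ with $2x\le x$. This is absurd,
as the monoid is a direct limit of free monoids. So
$\theta I_D\setminus\theta J_D$ contains a component $D'$, and
$I_{D'}=\theta I_D$ because $\theta J_D$ is the largest proper ideal. The rest
follows from symmetry and the description of the homomorphisms onto $\N$.
\end{proof}

Let $\partial$ be an endomorphism of $\mathbf R^n$. Call an isomorphism
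$j:\ker\partial\to\coker\partial$ \emph{positive} if
$\det(\partial+\varepsilon\tilde j)>0$ for small $\varepsilon>0$, where
$\tilde j$ is any endomorphism inducing $j$. The lowest coefficient of this
polynomial in $\varepsilon$ is non-zero and depends only on $j$. A
quasi-isomorphism between two such complexes \emph{preserves orientation} if
$j$ and its transport are always both positive or both not positive. For
invertible $\partial,\partial'$ this says that $\det\partial\det\partial'>0$.

\begin{dfn}
An equivalence is \emph{oriented} if $D$ is finite exactly when $D'$ is, and
the induced isomorphism $H_*(C(D);\mathbf R)\to H_*(C(D');\mathbf R)$ preserves
orientation for each finite $D$ other than a cycle without exits.
\end{dfn}

\begin{lem}\label{orient}
An isomorphism of complexes preserves orientation if and only if
$\det\phi_0\det\phi_1>0$. The inclusion of a finite graph in one obtained by
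adding finitely many sources preserves orientation. If two complexes and a
homotopy equivalence, with its inverse and homotopies, depend continuously on a
parameter, then preservation of orientation is a locally constant property.
\end{lem}

\begin{proof}
The first two statements follow from the definition. For the third, let $\psi$
be the inverse of $\phi:C\to C'$, with $1-\phi_0\psi_0=\partial'k$. Add to $C$
the complex $1:C_0'\to C_0'$, and to $C'$ the complex $1:C_0\to C_0$. Then
\[
\Phi_0(x,y)=(\phi_0x+\partial'ky,\ \psi_0y-x),\qquad
\Phi_1(z,y)=(\phi_1z+ky,\ \psi_0y-\partial z)
\]
is a chain map inducing $\phi_*$. The map $\Phi_0$ is invertible, hence so is
$\Phi_1$, and $\det\Phi_0\det\Phi_1$ is continuous and never zero.
\end{proof}

\section{Invariance}\label{inv}

Let $A$ be $C^*(E)$ or $\LC(E)$. For a vector $x$, let $P(x)$ be the direct sum
of $x_v$ copies of each $p_vA$. The Toeplitz algebra $\mathcal T(E)$ is an
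extension of $C^*(E)$ by $\bigoplus_v\K$. We identify $K_0$ of this ideal with
$C_1(E)$, taking $\rho_v$ to be the class of $p_v-\sum_{s(e)=v}s_es_e^*$. By
\cite[\S8]{ka} we have $K_0(\mathcal T(E))=C_0(E)$ and $K_1(\mathcal T(E))=0$,
and the inclusion of the ideal induces $\partial$.

An isomorphism $g:P(x)\to P(y)$ is a matrix over $C^*(E)$. Lifting its entries
to the corresponding corners of $\mathcal T(E)$ gives a Fredholm index
$\ind g\in C_1(E)$ (compare \cite{cpr}). The index is additive for composites
and direct sums, and $\partial\ind g=x-y$. If $x$ and $y$ are supported in a
hereditary set $H$, then $\ind g\in C_1(H)$. The column
$R_v=(s_e^*)_{s(e)=v}:P(v)\to P(a_v)$ has index $\rho_v$.

\begin{thm}\label{nec}
A Morita equivalence between $C^*(E)$ and $C^*(F)$, or between the rings
$\LC(E)$ and $\LC(F)$, gives an equivalence $(\theta,\phi)$ in which $\theta$
is the induced map on projective modules.
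\end{thm}

\begin{proof}
Let $\Phi$ be the functor on finitely generated projective modules. Choose
vectors $\phi_0v$ and isomorphisms $\alpha_v:\Phi P(v)\to P(\phi_0v)$, and
extend them to direct sums. For $g:P(x)\to P(y)$ put
$g^\alpha=\alpha_y\Phi(g)\alpha_x^{-1}$, and define
$\phi_1\rho_v=\ind R_v^\alpha$. We claim that
\begin{equation}\label{natural}
\ind g^\alpha=\phi_1(\ind g).
\end{equation}
Both sides are additive and they agree on each $R_v^{\pm1}$. After adding
identities and composing with a direct sum of these maps, we may assume that
$g$ is an automorphism of index zero.

For $C^*(E)$ the class of $g$ in $K_1$ is then zero, because
$K_1(\mathcal T(E))=0$, and so $\ind g^\alpha=0$. For $\LC(E)$, the matrix $g$
is defined over a finite subgraph $E'$ in which each vertex emits all or none
of its edges. By \cite{abc}, $K_1(\LC(E'))$ is an extension of the finitely
generated free group $\ker\partial_{E'}$ by a quotient of a power of
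$\mathbf C^\times$. The index maps this group onto $\ker\partial_{E'}$, so the
kernel of the index is the divisible subgroup. As $C_1(F)$ is free, again
$\ind g^\alpha=0$. This proves the claim.

Define $\psi$ in the same way from the inverse functor and isomorphisms
$\beta_w$. Composing gives isomorphisms $\eta_v:P(v)\to P(\psi_0\phi_0v)$. Put
$h(v)=\ind\eta_v$. Then $\partial h=1-\psi_0\phi_0$. Comparing $R_v$ with
$(R_v^\alpha)^\beta$ and using \eqref{natural} gives
$h\partial=1-\psi_1\phi_1$. The other homotopy is obtained likewise. All the
vectors associated with $v$ lie in $\gen v$ or $\theta\gen v$, so all the maps
are filtered, and $[\phi_0v]=\theta[v]$.
\end{proof}

Another choice $\alpha'$ changes $\phi$ by the homotopy
$v\mapsto\ind(\alpha'_v\alpha_v^{-1})$. So the construction respects
composition up to homotopy.

\begin{thm}\label{necor}
The equivalence given by an isomorphism
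$G_E\times\mathcal R\cong G_F\times\mathcal R$ is oriented.
\end{thm}

\begin{proof}
A compact open set of units is a finite disjoint union of cylinder sets, so we
may take the $\alpha_v$ and $\beta_w$ to be given by bisections. An isomorphism
$P(x)\to P(y)$ given by a bisection is a composite of permutations and maps
$R_v^{\pm1}\oplus1$, and its index counts the latter with signs. Hence the
construction of $\phi$ commutes with deleting an ideal and with passing to
covering graphs. Restrict to the paths which eventually stay in a component
$D$. We obtain a groupoid $\mathcal G$ of which $G_D$ and $G_{D'}$ are full
clopen reductions, and this equivalence induces the given map
$H_*(C(D))\to H_*(C(D'))$.

Suppose that $D'$ is finite. Conjugation by the $\beta_w$ carries its edges to
finitely many compact bisections of $G_D\times\mathcal R$, which involve only
finitely many edges of $D$. If $D$ had another edge $e$, the cocycle counting
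occurrences of $e$ would vanish on these bisections. They generate a groupoid
containing a conjugate of every isotropy element, so the cocycle would vanish
on all isotropy. But $e$ lies on a cycle. Thus $D$ is finite, and the converse
holds by symmetry.

Now let $D$ be finite. Suppose first that there is a continuous cocycle
$c:\mathcal G\to\Z$ which is constant on the bisection of each edge of $D$ and
of $D'$, and has positive sum along each cycle of either graph. Expand the
$\alpha_v$ and $\beta_w$ until $c$ is constant on each of their summands, and
lift them $\Z$-equivariantly to the skew products by $c$. The proof of
Theorem~\ref{nec}, applied to the skew product graphs, gives a homotopy
equivalence of complexes of $\Z[t^{\pm1}]$-modules with differentials
\[
\partial_t\rho_v=v-\sum_{s(e)=v}t^{c(e)}r(e).
\]
At $t=1$ it is the given one. For both graphs $\det\partial_t\to1$ as
$t\downarrow0$, since each term of the determinant other than $1$ is a product
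over cycles. So orientation is preserved for small $t>0$, and by
Lemma~\ref{orient} also for $t=1$.

In general, if $D$ is not a cycle without exits, let $c$ be the length cocycle
of $D'$. The periodic paths in $D$ are not isolated in $E^\infty$. At such a
path $\mu^\infty$, an isotropy element of positive length acts as
$x\mapsto\mu x$ for a suitable cycle $\mu$, and maps arbitrarily small
neighbourhoods into themselves. Its inverse does not, since iterating it drives
every other nearby path out of the cylinder set of $\mu$. This distinction is
invariant under isomorphism and conjugation, so $c$ is positive on the cycles
of $D$. For large $n$, $c$ is constant on the edges of the higher block graph
$D^{[n]}$, which has the same groupoid as $D$. Apply the previous paragraph to
$D^{[n]}$ and $D'$ using $c$, and to $D$ and $D^{[n]}$ using the length cocycle
of $D$.
\end{proof}

For a finite irreducible graph this recovers the invariance of $\det(1-A)$, due
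to Matsumoto and Matui \cite{mm}.

\section{Substitutions}\label{subs}

\begin{dfn}
The \emph{flow moves} are the addition of a source with any non-zero row, and
the \emph{substitutions}. A substitution \emph{at $v$ using $w\ne v$} replaces
an edge $e$ from $v$ to $w$ by edges $[ef]$ from $v$ to $r(f)$, one for each
$f\in s^{-1}(w)$, or is the reverse of this operation.
\end{dfn}

A substitution is made up of the constructions of \cite{bp}. We in-split $w$ so
as to isolate $e$, after adding a source if no other edge enters $w$, and then
undo an out-delay at $v$. Replacing $ef$ by $[ef]$ in infinite paths identifies
the two groupoids. On the algebras we have $s_{[ef]}=s_es_f$ and
$s_e=\sum_fs_{[ef]}s_f^*$. Adding a source embeds the algebra as a full corner.
So each flow move gives an oriented equivalence which fixes the vertices, and
fixes $\rho_x$ unless the move is at $x$.

Substitutions at $v$ can replace $a_v$ by any vector which has the same class
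when the relation at $v$ is omitted. Our goal is Proposition~\ref{rows}, a
relative form of the positive factorisation theorems of Franks \cite{f} and
Boyle \cite{b}.

\begin{lem}\label{hub}
Let $v$ lie in a non-cyclic component, let $X\subseteq\gen v$ be finite, and
add a source $o$ with row $v$. Substitutions at $v$ and $o$ produce rows,
supported on $X$, $o$ and the vertices originally reachable from $v$, with
\[
a_v-v,\ a_o-o\ \ge\ v+o+\sum_{x\in X}x.
\]
\end{lem}

\begin{proof}
Expand $a_v$ along two first-return paths to get $a_v=2v+c$. A reverse
substitution gives $a_v=v+o+c$, and then a substitution at $o$ gives
$a_o=v+o+c$. Each further substitution at $v$ using $o$ adds $v+c$ to $a_v$.
With the relations at $v$ and $o$ omitted, $v+c$ still generates an ideal
containing $X$, by (M1). So a large multiple of $v+c$ can be replaced by
$v+\sum_{x\in X}x+c'$, with $c'$ supported on vertices originally reachable
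from $v$. Finally substitute at $o$ using $v$.
\end{proof}

\begin{lem}\label{sl}
Let $G$ be an abelian group. Let $P\subseteq G$ be closed under addition, and
suppose that for $g\in G$ and $p\in P$ we have $g+np\in P$ for all large $n$.
Let $k\ge3$, $B\in P^k$ and $\mathcal U=\{U\in SL_k(\Z):UB\in P^k\}$. Then each
$U\in\mathcal U$ is joined to the identity, within $\mathcal U$, by operations
which add one row to another or subtract one from another.
\end{lem}

\begin{proof}
Suppose first that $U_0,U_1\in\mathcal U$ have the same $j$th row. Then
$U_1U_0^{-1}$ is a product of operations which do not alter row $j$. Apply them
to $U_0$, each time first adding row $j$ sufficiently often to the row about to
be altered. We stay in $\mathcal U$ and reach a matrix whose rows differ from
those of $U_1$ by multiples of row $j$. Further additions of row $j$, to this
matrix and to $U_1$, join the two.

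Let $u$ be the first row of $U$. There are $n_i\ge0$ such that the integers
$u_i-n_iu_k$, $i<k$, have greatest common divisor $1$. Indeed, if $u_k\ne0$,
choose $n_1$ to make the first of them non-zero and $n_2$ by the Chinese
remainder theorem. Let $U_0\in\mathcal U$ be the identity matrix with its last
row replaced by $r=(n_1,\dots,n_{k-1},1)$. Some $U_1\in SL_k(\Z)$ has first row
$u$ and last row $r$, and adding $r$ to its middle rows brings it into
$\mathcal U$. Consecutive members of $1,U_0,U_1,U$ have a row in common.
\end{proof}

\begin{prop}\label{rows}
Let $F$ and $F^\sharp$ have the same vertices, and the same rows outside a
finite set $N$ containing $v$. Suppose that in both graphs $v$ lies in a
non-cyclic component, every vertex of $N$ reaches $v$, and $\gen v$ is the same
set $I\supseteq N$. Suppose that there is $U\in SL_N(\Z)$ such that, for
$x\in N$,
\[
\partial^\sharp\rho_x\equiv\sum_{y\in N}U_{xy}\,\partial\rho_y
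\quad\text{modulo }\operatorname{span}\{\partial\rho_w:w\in I\setminus N\}.
\]
Then, after two sources with row $v$ are added to each, the graphs are related
by finitely many substitutions at these sources and at vertices of $N$.
\end{prop}

\begin{proof}
Include the sources $o,o'$ in $N$ and $I$, and extend $U$ by the identity. Let
$M'$ be the monoid on $I$ with the relations at $N$ omitted. It is the same for
both graphs. Let $P\subseteq\Gr M'$ be the set of classes of order units. Call
the row of $x\in N$ \emph{large} if $B_x=a_x-x$ is a vector and an order unit
of $M'$.

In either graph, $N$ and the supports of the rows of $N$ together generate $M'$
as an ideal, by (M1). Apply Lemma~\ref{hub} with $X$ equal to this set, less
$o$. The rows of $v$ and $o$ become large. Expand the row of any other $x\in N$
until it contains $v$, and substitute twice using $v$. This adds $2B_v$, and so
makes the row large. These substitutions change the tuple
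$(B_x)\in(\Gr M')^N$ by elementary operations. Hence the two graphs now give
tuples in $P^N$ related by an element of $SL_N(\Z)$.

By (M2), a tuple in $P^N$ determines the large rows up to substitutions using
vertices outside $N$. If $y\in N\setminus\{x\}$, the order unit $B_x$ has an
expansion in $M'$ containing $y$, and a substitution using $y$ then replaces
$B_x$ by $B_x+B_y$. Subtraction is the reverse move. Lemma~\ref{sl} completes
the proof.
\end{proof}

\section{Splices and flips}\label{flips}

Let $v$ lie in a non-cyclic component and let $1\le n\le\infty$. The
\emph{splice of length $n$} at $v$ adds an edge from $v$ to $g_1$, where
$g_i,g_i'$ ($1\le i<n+1$) are new vertices with rows
\[
a_{g_i}=g_{i-1}+g_i+g_i'+g_{i+1},\qquad a_{g_i'}=g_i+g_i'.
\]
Here $g_0=v$, and $g_{n+1}=0$ if $n$ is finite. The splice of length $1$ is the
Cuntz splice. Fix a set of non-cyclic components and a vertex in each, and let
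$E[n]$ be the result of splicing at all these vertices.

\begin{lem}\label{splice}
There is an equivalence from $E$ to $E[n]$ which fixes the vertices of $E$. It
is oriented if $n=2$, or if the spliced components are infinite.
\end{lem}

\begin{proof}
Define $\iota:C(E)\to C(E[n])$ by $\iota\rho_v=\rho_v-\rho_{g_1'}$ at each
spliced vertex, fixing the other basis elements. It is a chain map, as
$\partial\rho_{g_1'}=-g_1$. The block of $\partial$ on one splice has the form
$-\left(\begin{smallmatrix}T&1\\1&0\end{smallmatrix}\right)$. It is invertible
over $\Z$, with determinant $(-1)^n$ when $n$ is finite. So the new basis
elements of $C_1$ and their boundaries span a contractible complement to
$\iota C(E)$. All vertices of a splice generate $\gen v$, so this decomposition
is filtered.

By (M2) the relations of $M_E$ hold in $M_{E[n]}$. Conversely, send each new
vertex to the order unit of $\gen v$ whose class in $\Gr\gen v$ is given by the
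projection onto $\iota C(E)$. Such an element exists by (M4), and by (M2) this
defines an inverse homomorphism. The statement about orientation follows from
the value of the determinant.
\end{proof}

The next proof adapts Cuntz's argument for the Cuntz splice, as presented in
\cite{r,errs2}.

\begin{lem}\label{cuntz}
There is a Morita equivalence between $C^*(E[2])$ and $C^*(E[\infty])$ which
fixes the classes of the vertices of $E$.
\end{lem}

\begin{proof}
Add to each splice infinitely many sources with row $g_1$. Delete the two edges
joining a splice to $v$, and let $\mathcal E_n$ be the universal algebra for
what remains of it, with the Cuntz--Krieger relation at $g_1$ weakened to an
inequality. Put $p=p_{g_1}$, and let $e\le p$ be the gap projection. The
algebra of the whole graph is universal for copies of $\mathcal E_n$, the
generators coming from $E$, and the joining edges. The relations involve
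$\mathcal E_n$ only through $p$, $e$ and orthogonality to the other vertices.
So it is enough to show that
$(\mathcal E_2,p,e)\cong(\mathcal E_\infty,p,e)$.

The projection $e$ is minimal and generates an essential ideal $\K$. The
quotient is a purely infinite simple graph algebra with zero $K$-theory. Hence
$K_0(\mathcal E_n)=\Z[e]\cong\Z$, and by the Kirchberg--Phillips theorem
$p\mathcal E_np$ is a unital essential extension of $\mathcal O_2$ by $\K$. The
relation at $g_1'$ gives $[p]=0$. So a lift of the row formed by the two
generators of $\mathcal O_2$ has index zero, and can be chosen unitary. The
extension therefore splits unitally, and Voiculescu's theorem gives
$p\mathcal E_2p\cong p\mathcal E_\infty p$. Conjugating by a unitary in $1+\K$,
we may assume that $e$ goes to $e$.

Finally, $p$ is full. Because of the added sources, the Hilbert module
$(1-p)\mathcal E_np$ has the standard module as a summand, so it is standard by
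Kasparov's stabilisation theorem. Thus $\mathcal E_n\cong p\mathcal E_np\otimes\K$,
with $p\mathcal E_np$ as the first corner.
\end{proof}

Our second construction plays the part of the move (P) of \cite{errs}. We need
the following form of the Brown--Douglas--Fillmore theorem for
$B=\mathcal O_\infty\otimes\K$:
\begin{itemize}
\item[$(*)$] Two unitaries in $\mathcal M(B)/B$ with the same non-zero index in
$K_0(B)$ are conjugate by a unitary of $\mathcal M(B)$.
\end{itemize}
Indeed, they define unital essential extensions of $C(\mathbf T)$ with the same
class in $\operatorname{Ext}(C(\mathbf T),B)=K_0(B)$. Such extensions absorb
unital trivial extensions, as $B$ is stable, simple and purely infinite
\cite{ek}. The kernel of the map from the strong unital extension group to
$\operatorname{Ext}$ is the cokernel of $KK(C(\mathbf T),B)\to K_0(B)$
\cite{mt}, which is zero because $C(\mathbf T)$ has a character.

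\begin{lem}\label{flip}
Let $\{v\}$ be a cyclic component of $F$, with $a_v=v+d$ and $d\ne0$. Let
$d^\flat$ be a vector with $\gen{d^\flat}=\gen d$ and $d+d^\flat=0$ in
$\Gr\gen d$. Form $F^\flat$ by changing $a_v$ to $v+d^\flat$. Then there are a
finite set $S\subseteq\gen d$ and an isomorphism $C^*(F^\flat)\to C^*(F)$ which
fixes every $p_w$ and every $s_e$ with $s(e)\ne v$, and which identifies the
subalgebras generated by the edges with source in $S\cup\{v\}$.
\end{lem}

We call this a \emph{flip at $v$ using $S$}.

\begin{proof}
By (M2), $[2d+d^\flat]=[d]$. Choose $S$, containing the supports of $d$ and
$d^\flat$, so that this relation and $\gen d=\gen{d^\flat}$ follow from the rows
of $S$. Let $A\subseteq C^*(F)$ be generated by the edges with source in
$S\cup\{v\}$. Put $Q=1_A-p_v$, and let $\mathcal I$ be the ideal of $A$
generated by $Q$. Then $QAQ$ is generated by the edges with source in $S$.

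Let $s$ be the generator for the loop at $v$ and put $q=p_v-ss^*$. This
projection has class $[d]$, so it is properly infinite, and $qAq$ contains a
unital copy of $\mathcal O_\infty$. The closed span $B$ of the
$s^i\mathcal O_\infty s^{*j}$ is isomorphic to $\mathcal O_\infty\otimes\K$. It
contains an approximate unit for $p_v\mathcal Ip_v$, and $C^*(s,B)$ embeds in
$\mathcal M(B)$.

Take a non-zero projection $q_1\in B$ of class $-[q]$. The unit of
$\mathcal M(B)$ is a strict sum of projections equivalent to $q_1$. The
associated unilateral shift has the same index as $s^*$. By $(*)$ it is
conjugate to an isometry $s'\in s^*+B$. The projections $p_v-s'^ns'^{*n}$ form
an approximate unit for $B$, and $q'=p_v-s's'^*$ is full in $B$ with class
$-[q]$. By (M2) for $A$, $q'$ has class $[d^\flat]$. So there are partial
isometries $t_f\in A$, indexed by the edges of $F^\flat$ from $v$ to other
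vertices, with $t_f^*t_f=p_{r(f)}$ and $\sum_ft_ft_f^*=q'$.

With the unchanged generators, $s'$ and the $t_f$ form a Cuntz--Krieger
$F^\flat$-family. Every $y\in p_vAQ$ is the limit of the sums
$\sum_{i<n}\sum_fs'^it_f(t_f^*s'^{*i}y)$, in which the bracketed terms lie in
$QAQ$. So $s'$, the $t_f$ and $QAQ$ generate an algebra containing
$\mathcal I$. It contains $s\in s'^*+\mathcal I$, and therefore equals $A$.
Thus $C^*(F^\flat)\to C^*(F)$ is onto. It fixes the vertex projections and the
cycles without exits, so it is injective by the general Cuntz--Krieger
uniqueness theorem \cite{sz}.
\end{proof}

\section{Classification}\label{class}

\begin{dfn}
A sequence $E_0,E_1,\dots$ of graphs, each obtained from the last by a flow
move or a flip, \emph{converges} if every vertex lies in a finite set $S$ with
the following property: only finitely many of the moves are made at vertices of
$S$, and these use only vertices of $S$. Each row is then eventually constant,
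and the eventual rows define the \emph{limit} $E_\infty$. Finite sequences are
allowed.
\end{dfn}

\begin{prop}\label{limit}
For a convergent sequence, $C^*(E_\infty)=\varinjlim C^*(E_n)$, and $C^*(E_0)$
is the full corner determined by the vertices of $E_0$. If there are no flips,
these identifications preserve diagonals.
\end{prop}

\begin{proof}
The generators which are eventually unchanged form a Cuntz--Krieger
$E_\infty$-family in the direct limit. Let $S$ be as in the definition, and
note that finite unions of such sets have the same property. For large $n$ the
edges with source in $S$ form the same finite graph in $E_n$ and $E_\infty$. By
gauge-invariant uniqueness its algebra $A_S$ embeds in both. Hence
$C^*(E_\infty)\to\varinjlim C^*(E_n)$ is injective.

No move shrinks the algebra generated by the edges with source in $S$. So $A_S$
contains every generator $s_e$ of every $C^*(E_n)$ with $s(e)\in S$, and the map
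is onto. The statement about corners holds at each stage and passes to the
limit.

If there are no flips, the diagonals $\mathcal D_{E_n}$ increase and their
closed union contains $\mathcal D_{E_\infty}$. A projection
$s_\mu s_\mu^*\in\mathcal D_{E_m}$ lies in some $A_S$. The expectation onto
$\mathcal D_{E_n}$, for large $n$, fixes it and maps $A_S$ into
$\mathcal D_{E_\infty}$. This gives the reverse inclusion.
\end{proof}

A graph is \emph{reduced} if each cyclic component has only one vertex.
Substituting around each cyclic component, at one of its vertices, is a
convergent sequence with a reduced limit. A \emph{reduced form} of an arbitrary
graph is obtained in this way from a desingularisation.

\begin{dfn}
A \emph{match} between reduced graphs $E$ and $F$ consists of an equivalence
$(\theta,\phi)$ and sets $K\subseteq V$ of vertices, regarded as common to both
graphs, such that
\begin{itemize}
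\item[(i)] each $v\in V$ satisfies $\theta[v]=[v]$ and $\phi_0v=v$, and is
transient in $E$ exactly when it is transient in $F$;
\item[(ii)] each $v\in K$ has the same row in $E$ and $F$, this row is
supported in $V$, and $\phi_1\rho_v=\rho_v$.
\end{itemize}
The match is \emph{oriented} if the equivalence is.
\end{dfn}

The notion is symmetric. If $1-\psi\phi=\partial h+h\partial$, let $h'$ agree
with $h$ on $V$ and vanish on the other vertices of $F$. Then
$\psi+\partial h'+h'\partial$ satisfies (i) and (ii). Note also that
$V\cap D=V\cap D'$ for each component $D$.

A flow move on $F$ which is not made at a vertex of $K$ carries a match to a
match, provided that it preserves transience in $V$ and leaves $F$ reduced.
These two conditions need only be checked at the end of a chain of moves. In the
next two lemmas the graph $E$ is not changed, and \emph{no move is made at a
vertex of $K$}.

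\begin{lem}\label{insert}
Given a match and $v\in E^0\setminus V$, finitely many flow moves on $F$ give a
match with $V$ replaced by $V\cup\{v\}$. Oriented matches stay oriented.
\end{lem}

\begin{proof}
It is enough to produce a vertex of $F$ outside $V$, which we name $v$, that
has class $\theta[v]$ and is transient exactly when $v$ is transient in $E$.
For then $\phi_0v-v$ is a boundary in $C(\theta\gen v)$. We remove it by a
homotopy supported at $v$, which does not affect (ii).

If $v$ is transient, add a source whose row represents $\theta[v]$.

Suppose that $D=\{v\}$ is a cyclic component, and that $D'=\{w\}$ with
$a_w=w+d$. Then $w\notin V$. The homomorphism onto $\N$ shows that
$\theta[v]=[w+c]$ with $c\in\gen d$. By refinement $[c]=[c_1]+\dots+[c_n]$ with
$[c_i]\le[d]$. Write $[d]=[c_1+c']$ and change $a_w$ to $w+c_1+c'$. Add a
source $w_1$ with row $w+c_1$. Substitutions give first $a_w=w_1+c'$ and then
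$a_{w_1}=w_1+c_1+c'$. Now $w$ is transient and the component is $\{w_1\}$, with
$[w_1]=[w+c_1]$. After $n$ such steps its vertex has class $\theta[v]$.

Suppose that $v$ lies in a non-cyclic component $D$. If $D'\subseteq K$, then
no edge of $D$ leaves $D'$, so $D=D'\subseteq V$, which is false. Choose
$w\in D'\setminus K$. Add a source $v$ whose row represents $\theta[v]$ and is
supported on $D'\cup J_{D'}$; this row meets $D'$. Apply Lemma~\ref{hub} at $w$
with $X=\{v\}\cup\supp a_w$. The component becomes $D'\cup\{v,o\}$.
\end{proof}

Call $v\in V\setminus K$ \emph{last} if it lies in a non-cyclic component $D$
of $E$ with $D\setminus K=\{v\}$.

\begin{lem}\label{freeze}
Given a match, let $v\in V\setminus K$ have a row $b$ in $E$ which is supported
in $V$. If $v$ is last, assume that the match is oriented and that
$D'\setminus K$ is finite. Then finitely many moves on $F$ give a match with
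$K$ replaced by $K\cup\{v\}$. Oriented matches stay oriented. The moves are
flow moves, except that a flip may be needed if the match is not oriented, and
a Cuntz splice in $D'$ may be needed if $v$ is last and $D$ is infinite.
\end{lem}

\begin{proof}
Put $z=\phi_1\rho_v$, so that $\partial z=v-b$. After some preliminary moves on
$F$ we shall pass to a graph $F^\sharp$ in which $v$ has row $b$. We shall also
find a filtered isomorphism $\kappa:C(F^\sharp)\to C(F)$ which fixes the
vertices and the $\rho_w$ for $w\in K$, and sends $\rho_v$ to $z$. Then
$\kappa^{-1}\phi$ gives the new match. Any sources needed along the way are
added to both $F$ and $F^\sharp$.

\emph{Case 1: $v$ is transient.} Let $Z$ be the set of vertices of $F$, other
than $v$, which are reachable from $\supp b$ and reach $v$. As $[b]=[v]$, all
sufficiently long paths from $\supp b$ end at vertices strictly below $v$. So
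$Z$ is finite and consists of transient vertices. Expand the row of each vertex
in $Z\setminus K$ until it misses $Z\cup\{v\}$. Any remaining path from
$\supp b$ to $v$ uses only rows of $K$, and so would put $v$ on a cycle of $E$.
Hence there is no such path.

The vectors $b$ and $a_v$ have a common expansion, which therefore does not use
the row of $v$. So substitutions change $a_v$ to $b$. Apply (M3) to the acyclic
set of vertices in $\gen v$ which reach $v$. It shows that the coefficient of
$\rho_v$ in $z$ is $1$. Let $\kappa$ send $\rho_v$ to $z$ and fix the other
basis elements. It is the identity on the complex of every component.

\emph{Case 2: $\{v\}$ is a cyclic component.} Write $b=v+d$ and, in $F$,
$a_v=v+d'$. Both $d$ and $d'$ generate $J=J_{D'}$. We have
$z\equiv\varepsilon\rho_v$ modulo $C_1(J)$ with $\varepsilon=\pm1$, and so
$d=\varepsilon d'$ in $\Gr J$. If $J=0$ the rows already agree. If
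$\varepsilon=1$, then $[d]=[d']$ by (M2), and substitutions change $a_v$ to $b$.
Otherwise the match is not oriented, and a flip changes $a_v$ to $b$. Define
$\kappa$ as in Case 1.

In the remaining cases $v$ lies in a non-cyclic component $D$. Put $J=J_{D'}$
and $H=D'\cup J$. Then $b$ is supported on $H$, and hence so is $z$.

\emph{Case 3: $v$ is not last.} We claim that the coefficients of $z$ on
$D'\setminus K$ have greatest common divisor $1$. Suppose that a prime $p$
divides them all, and work modulo $p$, $C(J_D)$ and $C(J)$. Then
$z=\sum_{x\in K\cap D}n_x\rho_x$, so $\phi_1$ kills the non-zero chain
$\zeta=\rho_v-\sum n_x\rho_x$. Now $\partial\zeta$ is supported on $V$, where
$\phi_0$ is the inclusion, so $\partial\zeta=0$. This is impossible, since
$\phi$ induces a homotopy equivalence on these quotients.

Take a shortest path in $E$ from $v$ to $D\setminus(K\cup\{v\})$. Its interior
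vertices lie in $K$, so its endpoint $y$ lies in $V$, and hence in
$D'\setminus K$. Let $N\subseteq D'\setminus K$ be a finite set containing $v$,
$y$ and $(\supp z)\cap(D'\setminus K)$. By the claim, and as $|N|\ge2$, there
are $z_x\in C_1(H)$ for $x\in N$, with $z_v=z$, whose matrix of coefficients on
$N$ has determinant $-1$.

Let $X\subseteq H$ be a finite set containing $N$ and the supports of $a_x$ and
$\partial z_x$ for $x\in N$, and write $\sigma=\sum_{x\in X}x$. By (M4) there is
$z'\in C_1(H)$ with $-\partial z'\ge v+\sigma$. Add a source $o$ with row $v$
and put $z_o=z'-\rho_o$. Then $-\partial z_o\ge o+\sigma$. Add a large multiple
of $z_o$ to $z_x$ for each $x\in N\setminus\{v\}$, so that also
$-\partial z_x\ge o+\sigma$. The matrix of coefficients on $N\cup\{o\}$ now has
determinant $1$.

Let $F^\sharp$ have row $x-\partial z_x$ at each $x\in N\cup\{o\}$. Put
$\kappa\rho_x=z_x$ for these $x$, and fix the other basis elements. In
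$F^\sharp$, the vertex $v$ has row $b$ and reaches $y$ through $K$. Every other
vertex of $N\cup\{o\}$ has edges to all of $X\cup\{o\}$, including at least two
loops. So $D'\cup\{o\}$ is a non-cyclic component of $F^\sharp$, and $\gen v$ is
the same set as in $F$. Proposition~\ref{rows} leads from $F$ to $F^\sharp$. If
$D'$ is finite, $\kappa$ preserves orientation by Lemma~\ref{orient}.

\emph{Case 4: $v$ is last.} Then $D\subseteq D'$, and $X=D'\setminus D$ is a
finite set disjoint from $V$. The map $\phi$ restricts to a quasi-isomorphism
$C(D)\to C(D')$ which is the inclusion on vertices. So each $x\in X$ can be
written as $c_x+\partial z_x$, with $z_x\in C_1(H)$ and $c_x$ supported on
$D\cup J$. Applying (M4) to the graph on $D\cup J$ with row $b$ at $v$, we may
assume that $c_x$ is a vector with $c_x\ge v$.

Let $F^\sharp$ have row $b$ at $v$ and row $c_x$ at each $x\in X$. Put
$\kappa\rho_v=z$ and $\kappa\rho_x=z_x$, and fix the other basis elements. In
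$F^\sharp$ the set $X$ receives no edge from $H$. Modulo $C(J)$, the map
$\kappa$ agrees with $\phi$ on $C(D)$. So $\kappa$ is a quasi-isomorphism over
$H$, and, being the identity in degree $0$, it is an isomorphism. Let $U$ be its
block on $N=X\cup\{v\}$.

If $D$ is finite, then $\det U=1$ by Lemma~\ref{orient}. If $D$ is infinite and
$\det U=-1$, first apply a Cuntz splice to $F$ at $v$, and carry the match along
by the map $\iota$ of Lemma~\ref{splice}. Repeat the construction with $\iota z$
and $\iota z_x$, choosing $z_{g_1}\equiv-\rho_{g_1'}$ and
$z_{g_1'}\equiv-\rho_{g_1}$ modulo $\iota C_1(H)$. This multiplies the
determinant by $-1$. So in either event Proposition~\ref{rows} leads from $F$ to
$F^\sharp$. The new map $\kappa^{-1}\phi$ is the identity on $C(D)$, so the new
match is oriented.
\end{proof}

\begin{prop}\label{bf}
Let $(\theta,\phi)$ be an equivalence between reduced graphs $E$ and $F$.
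Suppose that it is oriented, or that all non-cyclic components of both graphs
are infinite. Then there are convergent sequences starting at $E$ and $F$ with
the same limit, and the resulting isomorphism $M_E\to M_F$ is $\theta$. In the
oriented case only flow moves are used.
\end{prop}

\begin{proof}
Start from the match with $V=K=\emptyset$ and proceed in rounds, interchanging
the two sides after each. In a round, take a finite set $S$ of vertices of the
current graph on one side. It is to contain every vertex at which, or using
which, a move has so far been made on that side. It is also to contain the next
vertex in a list which will eventually include all vertices of that side.
Lemma~\ref{insert} puts $S$ and the supports of its rows into $V$, and
Lemma~\ref{freeze} then puts $S$ into $K$. Only the graph on the other side
changes.

The set $K$ is always finite, so a last vertex can occur only in a finite
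component. This can happen only in the oriented case, where the hypothesis of
Lemma~\ref{freeze} then holds, and no splice is ever needed. No later move is
made at a vertex of $S$, so both sequences converge. Every vertex of either side
eventually lies in $K$, so the limits agree. Since $\theta$ fixes the classes of
the vertices in $V$ at each stage, it is the induced map.
\end{proof}

\begin{thm}\label{diag}
For arbitrary countable graphs $E$ and $F$ the following are equivalent:
\begin{itemize}
\item[(i)] $E$ and $F$ are diagonally equivalent;
\item[(ii)] there is an oriented equivalence $(\theta,\phi)$ from $E$ to $F$;
\item[(iii)] there are convergent sequences of flow moves, starting at reduced
forms of $E$ and $F$, which have isomorphic limits.
\end{itemize}
The isomorphism in \textup{(i)} can be chosen to induce $\theta$. If $E^0$ and
$F^0$ are finite, there is a diagonal-preserving isomorphism
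$C^*(E)\cong C^*(F)$ if and only if \textup{(ii)} holds with $\theta[1]=[1]$.
\end{thm}

\begin{proof}
Theorem~\ref{necor} gives (i)$\Rightarrow$(ii). With Proposition~\ref{limit} it
also allows us to pass to reduced forms. Proposition~\ref{bf} gives
(ii)$\Rightarrow$(iii), and Proposition~\ref{limit} gives (iii)$\Rightarrow$(i)
and the statement about $\theta$.

If $\theta[1]=[1]$, then in the common limit the units of $C^*(E)$ and $C^*(F)$
are finite sums of vertex projections with the same class. A common expansion
gives a partial isometry $\sum s_{\mu_i}s_{\nu_i}^*$ between them, and it
normalises the diagonal. The converse follows from Theorem~\ref{necor}, since a
diagonal-preserving isomorphism gives $G_E\cong G_F$ \cite[Theorem 5.1]{bcw}.
\end{proof}

\begin{thm}\label{morita}
For arbitrary countable graphs $E$ and $F$, the algebras $C^*(E)$ and $C^*(F)$
are Morita equivalent if and only if there is an equivalence $(\theta,\phi)$
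from $E$ to $F$. The Morita equivalence can be chosen to induce $\theta$.
\end{thm}

\begin{proof}
Necessity is Theorem~\ref{nec}. For sufficiency, pass to reduced forms and
splice every finite non-cyclic component. By Lemma~\ref{splice} and
Theorem~\ref{diag}, $C^*(E)$ is Morita equivalent to $C^*(E[2])$. By
Lemma~\ref{cuntz} it is then Morita equivalent to $C^*(E[\infty])$, with the
classes of the vertices of $E$ fixed. The same holds for $F$.
Lemma~\ref{splice} turns $(\theta,\phi)$ into an equivalence from $E[\infty]$ to
$F[\infty]$. All non-cyclic components of these graphs are infinite, so
Propositions~\ref{bf} and~\ref{limit} apply.
\end{proof}

We can now prove the two conjectures of Abrams and Tomforde \cite{at}.

\begin{cor}\label{atcor}
Let $E$ and $F$ be arbitrary countable graphs. If the rings $\LC(E)$ and
$\LC(F)$ are Morita equivalent, then so are $C^*(E)$ and $C^*(F)$. If the rings
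are isomorphic, then $C^*(E)\cong C^*(F)$.
\end{cor}

\begin{proof}
The first statement combines Theorems~\ref{nec} and~\ref{morita}. For the
second, identify the rings. Choose idempotents $e_1\le f_1\le e_2\le\cdots$,
where the $e_n$ are finite sums of vertices exhausting $E^0$ and the $f_n$ are
finite sums of vertices exhausting $F^0$. Let $c_1,c_2,\dots$ be the classes of
$e_1,f_1-e_1,e_2-f_1,\dots$. We have a Morita equivalence of the $C^*$-algebras
which induces the given identification of monoids. It exhibits $C^*(E)$ and
$C^*(F)$ as the compact operators on two Hilbert modules over $C^*(F)$. These
are direct sums of modules with classes $[e_n-e_{n-1}]$ and $[f_n-f_{n-1}]$
respectively. Each is therefore the direct sum of modules with classes
$c_1,c_2,\dots$, and so they are isomorphic.
\end{proof}

\begin{cor}\label{kp}
Strongly connected graphs $E$ and $F$ with infinitely many edges are diagonally
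equivalent if and only if $K_*(C^*(E))\cong K_*(C^*(F))$. If they have finitely
many vertices and the isomorphism preserves $[1]$, then there is a
diagonal-preserving isomorphism $C^*(E)\cong C^*(F)$.
\end{cor}

\begin{proof}
Each desingularisation is a single infinite component. By (M2) and (M4) its
monoid is $\{0\}\sqcup K_0$, so the filtration is trivial. Any isomorphism
between the homology groups of two complexes of free abelian groups is induced
by a homotopy equivalence. There is no orientation to check, and
Theorem~\ref{diag} applies.
\end{proof}

\begin{rmk}
Limits cannot be avoided in Theorem~\ref{diag}. The existence of a finite set
of vertices meeting every cycle is unaffected by sources, delays and proper
splittings. (For an in-splitting, replace a split vertex by the ranges of the
copies of its finitely many edges; in the split graph there are finitely many
such ranges.) The graph with one vertex and infinitely many loops has such a
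set, and its splice of infinite length does not. By Corollary~\ref{kp} the two
are diagonally equivalent.
\end{rmk}

\section{Connections with move equivalence}\label{moves}

In this section graphs have finitely many vertices and may have sinks and
infinite emitters. These are the \emph{singular} vertices, and the others are
\emph{regular}. To \emph{collapse} a regular vertex without loops, delete it and
replace each path of length two through it by an edge. A \emph{short delay} at a
singular vertex $u$ keeps finitely many of its edges, moves the rest to a new
vertex, and adds an edge from $u$ to that vertex. \emph{Move equivalence} is the
relation generated by these two operations.

This is the relation generated by the moves (S), (O), (I), (R) of \cite{so}, or
by the moves (S), (O), (I$-$), (R$+$) of \cite{er}. Indeed, a collapse is a
composite of those moves \cite[Theorem 5.2]{so}, and a reduction is a collapse
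up to a source. The two sides of a splitting are obtained by collapses from a
common graph, except that for an out-splitting at an infinite emitter the
original graph is replaced by a short delay of it. Flow moves using regular
vertices are move equivalences. This remains true if infinitely many edges are
substituted at once, since that is an in-splitting followed by a collapse.

After short delays, each singular vertex $u$ has a row $\infty\cdot d_u$ for some
vector $d_u$. We then use the desingularisation $\widehat E$ with tails
$u=u_0,u_1,\dots$ and $a_{u_n}=u_{n+1}+d_u$. The following is a variant of
\cite[Theorem 5.4]{so}.

\begin{lem}\label{T}
If $x\in E^0$ lies in $\gen{d_u}$, then changing the row of $u$ to
$\infty\cdot(d_u+x)$ is a move equivalence which fixes the classes of the
vertices.
\end{lem}

\begin{proof}
If $w\in\supp d_u$ is regular, substituting half of the edges from $u$ to $w$
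adds $\infty\cdot a_w$ to the row of $u$. The reverse operation adds any regular
vertex whose row is supported in $\supp d_u$. Suppose that $w\in\supp d_u$ is
singular, $w\ne u$, and $w$ has an edge to $y$. Make a short delay at $w$ keeping
this edge, and substitute as before. Then remove the edges from $u$ to the new
vertex by a reverse substitution which spares half of the edges to $y$, and undo
the delay. This adds $\infty\cdot y$. So both rows can be enlarged to the
saturated hereditary set generated by $d_u$.
\end{proof}

\begin{thm}\label{finite}
Two graphs with finitely many vertices are diagonally equivalent if and only if
they are joined by a finite chain of move equivalences and Cuntz splices in
components with infinitely many edges, or their inverses.
\end{thm}

\begin{proof}
Move equivalence implies diagonal equivalence \cite[Lemma 4.3]{crs}, and so do
these splices, by Lemma~\ref{splice} and Theorem~\ref{diag}. Conversely, suppose
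that $E$ and $F$ are diagonally equivalent, and identify the monoids of
$\widehat E$ and $\widehat F$. We first make the tails agree.

The Euler characteristic of $C(I)$ is the number of singular vertices in $I$.
There are finitely many ideals, so there is a bijection $u\mapsto u'$ between the
singular vertices with $\gen u=\gen{u'}$. If $u$ lies on a cycle, then
$\gen{d_u}=\gen u$ and $[u]$ dominates every element of this ideal. Otherwise
$\gen u$ has a unique homomorphism onto $\N$, which is $1$ on the tail and has
kernel $\gen{d_u}$. So $u$ and $u'$ are of the same kind and
$\gen{d_u}=\gen{d_{u'}}$. In both cases there are $k\ge0$, $m\ge1$ and vectors
$c_u,e_u$ on $\widehat F^0$, lying in $\gen{d_u}$, with
\[
[u']=[u_k]+[c_u],\qquad m[d_u]=[d_{u'}]+[e_u].
\]
Let $n$ exceed all the tail indices occurring in these vectors. By short delays
make the $u'_n$ the singular vertices of $F$. Use Lemma~\ref{T} to add $c_u$ and
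$e_u$ to the support of the row of $u'_n$, and make a further short delay keeping
$c_u+ne_u$. By (M2), the new singular vertex has class $[u_{k+nm}]$. By short
delays in $E$, make $u_{k+nm}$ singular there. We give both vertices the name
$u$.

If $u$ is not a sink, Lemma~\ref{T} and the reverse of a collapse give it the row
$\infty\cdot w_u$ in both graphs. Here $w_u$ is a new vertex, with row $md_u$ in
$E$ and $d_{u'}+e_u$ in $F$. If $u$ is a sink, read $w_u=0$. Finally shrink the
cyclic components to loops.

By Theorem~\ref{necor}, the new graphs $\widehat E$ and $\widehat F$ have an
oriented equivalence in which $\theta$ fixes each $[u]$ and $[w_u]$, and hence by
(M2) each $[u_n]$. Let $K$ be the union of the tails, and let $V$ consist of $K$
and the $w_u$. For $x=u$ and $x=w_u$ choose $h(x)\in C_1(\gen x)$ with
$\partial h(x)=\phi_0x-x$. Put
\[
h(u_{n+1})=h(u_n)-h(w_u)-(\phi_1\rho_{u_n}-\rho_{u_n}),
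\]
and let $h$ vanish on the other vertices. Then $\phi-\partial h-h\partial$ makes
$K\subseteq V$ an oriented match.

Only finitely many vertices of either graph lie outside $K$. So finitely many
applications of Lemmas~\ref{insert} and~\ref{freeze} turn $\widehat F$ into a
graph containing $\widehat E$ as a hereditary subgraph. The finitely many other
vertices lie in its saturation, so they can be removed one at a time as sources.
We have used finitely many flow moves and Cuntz splices in infinite components,
none of them at a tail vertex. Cutting off the tails beyond all the vertices
involved gives the required chain.
\end{proof}

The conjecture of \cite{er} asserts that diagonal equivalence is move
equivalence. It also asserts that diagonal-preserving isomorphism is generated by
the moves (O), (I$+$) and (R$+$), each of which is a move equivalence preserving
the class of the unit. Neither assertion holds.

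\begin{thm}\label{false}
\begin{itemize}
\item[(i)] The graph $E$ with matrix
$\left(\begin{smallmatrix}1&1\\0&\infty\end{smallmatrix}\right)$ and its Cuntz
splice $F$ at the infinite emitter are diagonally equivalent, but not move
equivalent.
\item[(ii)] The graphs $E$ and $F$ with matrices $(\infty)$ and
$\left(\begin{smallmatrix}3&1\\ \infty&\infty\end{smallmatrix}\right)$ have
$C^*$-algebras which are isomorphic by a diagonal-preserving map, but they are
not related by \textup{(O)}, \textup{(I$+$)} and \textup{(R$+$)}.
\end{itemize}
\end{thm}

\begin{proof}
Consider graphs with exactly one singular vertex $u$. For $x\in\Z^{E^0}$, let
$\omega_E(x)$ be the determinant of the matrix with row $v-a_v$ at each regular
$v$ and row $x$ at $u$. This defines a homomorphism
$\omega_E:K_0(C^*(E))\to\Z$.

The order isomorphisms of $K_0$ induced by move equivalences preserve $\omega$.
For a collapse at $w$, use row $w$, whose diagonal entry is $1$, to clear column
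$w$. For a short delay, take $x$ supported on the old vertices. The new column
has a single non-zero entry $-1$, in row $u$. Interchanging row $u$ with the new
row and expanding along this column recovers $\omega_E(x)$.

In (i), let $v$ be the first vertex. Then $\omega_E(x)=x_v$. This map is induced
by the quotient map onto $C(\mathbf T)$, so it is non-negative on $K_0^+$. The
splice contributes a diagonal block of determinant $-1$, so $\omega_F(v)=-1$.
Hence the graphs are not move equivalent. They are diagonally equivalent by
Theorem~\ref{finite}.

In (ii), $\omega_E(x)=x$ and $\omega_F(x)=x_1-2x_2$ are isomorphisms of $K_0$ onto
$\Z$, and both $K_1$-groups vanish. We have $\omega_E([1])=1$ and
$\omega_F([1])=-1$. So the unit generates $K_0$ in both cases, and
Corollary~\ref{kp} gives the isomorphism. But $\omega([1])$ is preserved by the
three moves.
\end{proof}

\end{document}
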